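# Equivariant ideals of polynomials over unordered domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let the variables of a polynomial ring be the elements of a countable structure with finitely many relations, and let self-embeddings of the structure rename them. Ghosh and Lasota found a well-quasi-order condition that is necessary for finite generation of all invariant ideals, and sufficient when the structure is totally ordered. We prove that the condition is always sufficient, and that it can be tested on finite substructures with two labels. The proof constructs the missing order. As applications, we characterise the permutation groups of a countable set for which Hilbert's Basis Theorem holds up to symmetry, and prove two conjectures of Pouzet for relations of arbitrary arity.

## 1 Introduction

Hilbert's Basis Theorem says that polynomials in finitely many variables over a Noetherian ring again form a Noetherian ring. With infinitely many variables this fails, but symmetry can restore it. Suppose the variables are the elements of a *domain* $\mathcal A$, that is, a countable structure with finitely many relations. An ideal is *equivariant* if it is closed under renaming variables along embeddings $\mathcal A\to\mathcal A$. We ask when every such ideal is generated by finitely many polynomials and their renamings.

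Ghosh and Lasota [9] showed that $\mathcal A$ must be *$\omega$-well structured*: its monomials must be well quasi ordered by divisibility up to renaming. They proved the converse for totally ordered domains, where leading monomials commute with renaming. They also stated the conjecture, attributed to Pouzet, that a suitable order can always be added. We prove this conjecture.

**Example 1.** Take any countable set of infinite binary words, with the ternary relation "$y$ and $z$ share a longer prefix than $x$ and $y$". Its finite substructures are sets of leaves of finite trees. By Kruskal's theorem they are well quasi ordered, even when some leaves are marked. Our theorem shows that this alone makes all equivariant ideals finitely generated, with no need to find an order or to examine self-embeddings. In contrast, an infinite path fails the test, because finite paths with marked ends form an antichain. ◁

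**Contribution.** We prove that the equivariant Hilbert's Basis Theorem holds exactly for $\omega$-well structured domains (Theorem 6). The property depends only on the finite substructures of the domain, and two labels suffice to test it. We also show that $\omega$-well structured and well structured domains coincide, which was left open in [9]. Our results concern existence of finite bases, and we make no algorithmic claims.

**Structure of the paper.** Section 2 fixes notation. Section 3 derives the characterisation from an ordering theorem, which is proved in Sections 4–6. Sections 7 and 8 give applications.

**Related research.** Finite generation for the equality domain and for $(\mathbb N,\le)$ goes back to [1, 4, 11]. For permutation groups, necessary conditions appear in [13], and highly homogeneous groups are treated in [14]. Ghosh and Lopez [10] compute equivariant Gröbner bases, assuming an invariant total order.

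Pouzet conjectured that a hereditary class of finite structures that is well quasi ordered with two labels remains so with arbitrary well-quasi-ordered labels, and that total orders can be added to such a class [17], [18, Problems 9(1) and 12]. The closest earlier work settles both conjectures for *finite graphs*. Dumas and Lopez [5] proved them under bounded clique-width, and Duron, Mählmann and Toruńczyk [6] showed that this assumption is automatic. The problem of [9] needs two further steps: relations of arbitrary arity, and maps between finite sets that extend to self-embeddings of one infinite ordered structure.

We borrow several ideas. Small witnesses that must miss a block of a long partition are used in [6], and our ladders resemble the Brignall–Cocks patterns used there. Our unbreakable sets adapt the well-linked sets of [16]. Cutting along indiscernible sequences is inspired by the work of Shelah and of Braunfeld and Laskowski [3]. The uncrossing in Section 5 adapts Geelen, Gerards and Whittle [8], and its levels play the role of Friedman's gap condition, which is also used in [5]. Section 6 codes dense trees by trees of chains, following Corominas, Thomassé and McKay (see [15]), and relies on theorems of Kříž [12].

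## 2 Preliminaries

We fix a finite relational signature that includes equality, and a bound $k$ on its arities. Substructures are induced, and embeddings preserve and reflect relations. A class is *hereditary* if it is closed under isomorphism and substructures. The *age* of a structure is the class of finite structures that embed in it. Rings are commutative and nonzero. We write $[n]=\{1,\dots,n\}$, and wqo for well quasi order.

**Well structured domains.** The ring $\mathbb K[\mathcal A]$ is *equivariantly Noetherian* if every equivariant ideal is generated by the renamings of finitely many polynomials.

Let $Q$ be a quasi order. For labellings $\ell:B\to Q$ and $\ell':B'\to Q$ of finite subsets of $\mathcal A$, put $\ell\le\ell'$ if some self-embedding $\iota$ satisfies $\iota(B)\subseteq B'$ and $\ell(b)\le\ell'(\iota b)$ for all $b\in B$. The domain is *well structured* if this is a wqo whenever $Q$ is. It is *$\omega$-well structured* if this is a wqo for $Q=(\mathbb N,\le)$.

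**Definition 2.** A class $\mathcal C$ of finite structures is *marked-wqo* if the pairs $(B,M)$, with $M\subseteq B\in\mathcal C$, form a wqo under embeddings $g:B\to B'$ such that $g(M)\subseteq M'$. ◁

**Theorem 3** ([9, Theorems 11, 12 and Lemma 13]). *If $\mathbb K[\mathcal A]$ is equivariantly Noetherian for some ring $\mathbb K$, then $\mathcal A$ is $\omega$-well structured. If $(\mathcal A,\le)$ is $\omega$-well structured for some total order $\le$, then $\mathbb K[\mathcal A]$ is equivariantly Noetherian for every Noetherian $\mathbb K$.*

**Rank.** Work in a structure $S$, and put $X^c=S\setminus X$. Write $\bar x\equiv_C\bar x'$ if the tuples satisfy the same atomic formulas with parameters in $C$. When $C$ is empty we omit it and say that the tuples have the same *type*. For tuples in $X$, write $\bar x\sim_X\bar x'$ for $\bar x\equiv_{X^c}\bar x'$. Put
$$T(X)=X^k/{\sim_X},\qquad \rho(X)=|T(X)|.$$
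We call $\rho(X)$ the *rank* of $X$. It does not increase when both $S$ and $X$ are restricted to a substructure.

A set $C\subseteq X^c$ *controls* $X$ if $\equiv_C$ implies $\sim_X$ on tuples in $X$. It suffices to check this on $k$-tuples. A set $R\subseteq X$ *represents* $X$ if $R^k$ meets every class in $T(X)$. For $X\subseteq Y$, the natural map $T(X)\to T(Y)$ is injective exactly when $Y^c$ controls $X$, and surjective exactly when $X$ represents $Y$.

**Lemma 4.**

(a) *If $R$ represents $X$, then $R$ controls $X^c$.*

(b) *If $C$ controls $X$ and $D$ controls $Y$, then $(C\cap Y)\cup D$ controls $X\cap Y$.*

(c) *If a set disjoint from $X$ controls $Y$, then $T(X\cap Y)\to T(X)$ is injective.*

(d) *If a subset of $X$ represents $Y$, then $T(X)\to T(X\cup Y)$ is surjective.*

*Proof.* For (a), replace the parameters from $X$ in an atomic formula by a $\sim_X$-equivalent tuple in $R$.

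For (b), let two tuples in $X\cap Y$ be equivalent over $(C\cap Y)\cup D$. Append any tuple from $C\cap Y$ to both and use $D$. This shows that they are equivalent over $C\cup Y^c$. Now append any tuple from $X\setminus Y$ and use $C$. This shows that they are equivalent over $X^c\cup Y^c$.

Part (c) follows from (b) with $C=X^c$. For (d), replace the part of a tuple that lies in $Y$ by its representative. ∎

A set controlled by $n$ elements has rank at most some $\tau(n)$, as there are finitely many types over $n$ parameters. By (a), there is therefore a nondecreasing function $h$ with the following property: if $\rho(X)\le r$, then each of $X$ and $X^c$ has a representing set and a controlling set of size at most $h(r)$.

**Well-behaved categories.** For infinite $M\subseteq\mathbb N$, let $[M]^\omega$ be the space of its infinite subsets, with the product topology. An *array* in a quasi order $Q$ is a locally constant map $F:[M]^\omega\to Q$. It is *bad* if $F(N)\not\le F(N\setminus\{\min N\})$ for all $N$. To *restrict* an array is to shrink $M$. An array with finitely many values has a constant restriction [7].

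In our categories, objects have underlying sets and morphisms are injections. Let $\mathcal O(Q)$ consist of the objects of $\mathcal O$ with all elements labelled in $Q$, compared by morphisms that weakly increase labels. The category $\mathcal O$ is *well-behaved* if, for every $Q$, every bad array $F$ in $\mathcal O(Q)$ has after restriction a *witness*. This is a bad array $F'$ in $Q$ such that $F'(N)$ is always one of the labels of $F(N)$.

Restriction gives three elementary facts.

- A union of two well-behaved full subcategories is well-behaved.
- A category of finite objects with finitely many isomorphism types is well-behaved. Indeed, make the type constant, and then also a position at which the comparison of labels fails.
- Let $Q_*$ be $Q$ with a new element $*$ incomparable to all others. A bad array in $Q_*$ restricts to one in $Q$.

An *$\mathcal O$-tree* is a rooted tree, with all vertices at finite depth, in which the children of each non-leaf $v$ form an object $H_v$ of $\mathcal O$. A morphism of $\mathcal O$-trees is a map $\theta$ on vertices such that, for every non-leaf $v$, there is a morphism $f_v:H_v\to H_{\theta v}$ with $\theta c$ equal to or below $f_v(c)$ for all $c\in H_v$.

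**Theorem 5** (Kříž [12]; see also [15]). *Countable total orders, with embeddings, form a well-behaved category. If $\mathcal O$ is well-behaved, so is the category of $\mathcal O$-trees.*

## 3 Equivariant Noetherianity

**Theorem 6.** *For every domain $\mathcal A$, the following are equivalent.*

1. *$\mathbb K[\mathcal A]$ is equivariantly Noetherian for every Noetherian ring $\mathbb K$.*
2. *$\mathbb K[\mathcal A]$ is equivariantly Noetherian for some ring $\mathbb K$.*
3. *$\mathcal A$ is $\omega$-well structured.*
4. *The age of $\mathcal A$ is marked-wqo.*
5. *$(\mathcal A,\le)$ is well structured for some total order $\le$.*
6. *$\mathcal A$ is well structured.*

The new implication is (4)⇒(5). It follows from a statement about all countable structures at once.

**Theorem 7.** *Let $\mathcal C$ be hereditary and marked-wqo. The countable structures with age contained in $\mathcal C$ can be totally ordered so that the ordered structures, with their embeddings, form a well-behaved category.*

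**Lemma 8.** *Let $\mathcal O$ be well-behaved and let $Q$ be a wqo. The members of $\mathcal O(Q_*)$ in which all but finitely many labels are $*$ form a wqo.*

*Proof.* A bad sequence $(O_n)$ gives a bad array $N\mapsto O_{\min N}$. Take a witness $F'$ with values in $Q$. For each fixed $\min N$ it has finitely many possible values. Restricting successively and diagonalising, we may assume that $F'(N)$ depends only on $\min N$. Its values then form a bad sequence in $Q$, a contradiction. ∎

**Proof of Theorem 6.** Theorem 3 gives (5)⇒(1) and (2)⇒(3). The implications (1)⇒(2) and (5)⇒(6)⇒(3) are immediate. For (3)⇒(4), label marked elements by $1$ and the others by $0$. For (4)⇒(5), take the order from Theorem 7 and apply Lemma 8 to labellings of the single object $(\mathcal A,\le)$. ∎

Throughout Sections 4–6, $\mathcal C$ is hereditary and marked-wqo.

## 4 Decompositions of bounded rank

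A *decomposition* of a finite nonempty structure $S$ is a binary tree of nonempty subsets, called *nodes*. Its root is $S$, its leaves are the singletons, and each inner node is the disjoint union of its two children.

**Theorem 9.** *There is $w$ such that every nonempty $S\in\mathcal C$ has a decomposition whose nodes have rank at most $w$.*

The main work is to show that an indiscernible sequence can be cut in two by a set of finite rank (Lemma 17).

**Lemma 10** (Small witnesses). *For every isomorphism-invariant property of pairs $(S,\bar c)$, with $S\in\mathcal C$ and $\bar c$ of fixed length, there is a bound $N$ as follows. If $(S,\bar c)$ has the property, then so does $(B,\bar c)$ for some substructure $B$ of size at most $N$.*

*Proof.* Otherwise there are inclusion-minimal pairs $(S_i,\bar c_i)$ with the property, of strictly increasing sizes. Mark the entries of $\bar c_i$. On a subsequence the number of marks is constant, and there are mark-preserving embeddings $S_1\to S_2\to\cdots$. These identify all marked sets with one finite set, so two of the tuples $\bar c_i$ are identified. This contradicts minimality. ∎

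We mostly apply this to failure of separability. Sets $P,P'$ are *$r$-separable* if some set of rank at most $r$ contains $P$ and is disjoint from $P'$.

**Symmetric structures.** Let $\Gamma=\operatorname{Aut}(\mathbb Q,<)$. A structure $\Omega$ is *symmetric* if its age is contained in $\mathcal C$ and $\Gamma$ acts on it by automorphisms with finite supports. Here $F\subseteq\mathbb Q$ *supports* $x$ if every $\sigma\in\Gamma$ fixing $F$ pointwise fixes $x$. Least finite supports exist [2], and "the support" means the least one.

The next lemma is the usual Ehrenfeucht–Mostowski construction.

**Lemma 11.** *For each $n$, let $(\bar w^n_F)_{F\subseteq[n]}$ be tuples in some $S_n\in\mathcal C$, with lengths depending only on $|F|$. Then there is a symmetric structure consisting of the entries of tuples $\bar w_F$, for finite $F\subseteq\mathbb Q$, with $\sigma\bar w_F=\bar w_{\sigma F}$. Moreover, for every finite $E\subseteq\mathbb Q$ there are $n$ and an increasing $e:E\to[n]$ with*
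$$(\bar w_F)_{F\subseteq E}\equiv(\bar w^n_{e(F)})_{F\subseteq E}.$$

*Proof.* Colour $E\subseteq[n]$ by the type of $(\bar w^n_F)_{F\subseteq E}$. Each size has finitely many colours. Ramsey's theorem gives arbitrarily large sets in which the colour of a subset depends only on its size. König's lemma then selects one colour for each size, so that any finitely many of the selected colours occur together in this way. These types define the structure. They include equality, so the action is well defined. ∎

**Ladders.** A set *splits* a tuple if it contains some but not all of its entries. Ladders are configurations that a set of small rank can rarely split.

**Definition 12.** Let $L$ be a set of elements and let $\bar y,\bar y'$ be $k$-tuples. An *$m$-ladder from $L$ to $(\bar y,\bar y')$* is a family of $m$-tuples $a\,\bar x_a\bar z_a$, one for each $a\in L$, with $|\bar x_a|=k$. These tuples are called *rungs*, and must satisfy:

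- (L1) All rungs are equivalent over the entries of $\bar y\bar y'$.
- (L2) $\bar x_a\bar y\not\equiv\bar x_a\bar y'$.
- (L3) If $U\subseteq[m]$ contains some but not all of the first $k+1$ positions, then exchanging the entries at $U$ between any two rungs changes the type of at least one of them. ◁

Ladders are preserved by embeddings and by shrinking $L$. Repeating an entry increases $m$.

**Lemma 13.** *For every $m$ there is $\kappa(m)$ such that no member of $\mathcal C$ contains both a set $L$ of size $\kappa(m)$ and $\kappa(m)$ tuples with an $m$-ladder from $L$ to each pair of them.*

*Proof.* Suppose there are such configurations $a_1,\dots,a_n$, $\bar y_1,\dots,\bar y_n$ for all $n$. For $|F|\le3$, let $\bar w^n_F$ list the elements $a_s$, the tuples $\bar y_t$, and the rung at $a_s$ of the ladder to $(\bar y_t,\bar y_{t'})$, for all indices in $F$ with $t<t'$. For larger $F$ let it be empty.

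Lemma 11 gives a symmetric structure with such a configuration indexed by $\mathbb Q$. For $J\subseteq\mathbb Q$, let $\Omega_J$ consist of the entries of all $\bar w_F$ with $F\subseteq J$.

Under the pointwise stabiliser of $[j,\infty)$, the $k$-tuples in $\Omega_{(-\infty,j)}$ form a finite number $r$ of orbits, independent of $j$. Hence:

$(*)$ In any substructure of $\Omega_{(-\infty,j)}\cup\Omega_{(j,\infty)}$, the trace of $\Omega_{(-\infty,j)}$ has rank at most $r$. It contains no $a_s$ with $s>j$.

Fix $q$ larger than both $2^mr^{m^k}$ and $2^kr\,\tau(h(r))$. Consider the windows $J_i=\{i,\dots,i+2q-1\}$, and put
$$S=\Omega_{J_1}\cup\dots\cup\Omega_{J_n},\qquad P=\{a_s:s\in J_1\},\qquad P'=\{a_s:s\in J_n\}.$$
Let $N$ be the bound of Lemma 10 for failure of $r$-separability of two sets of size $2q$, and take $n>2q(N+2)$. A substructure of size at most $N$ containing $P\cup P'$ is covered using $J_1$, $J_n$ and at most $N$ further windows. Some $j\in[n]$ avoids all these windows, so $(*)$ separates $P$ from $P'$ in that substructure. Thus some $X$ of rank at most $r$ separates them in $S$.

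The number of $s\in J_i$ with $a_s\in X$ goes from $2q$ to $0$ in steps of at most one. It therefore equals $q$ for some window $J$. By the choice of $q$, two of the tuples $\bar y_t$, $t\in J$, have the same positions in $X$, have $\sim_X$-equivalent parts in $X$, and have $\sim_{X^c}$-equivalent parts outside $X$. Call them $\bar y,\bar y'$, and consider the ladder to them inside $\Omega_J$.

Fewer than $q$ of its tuples $a\bar x_a$ are split by $X$. Otherwise two of the corresponding rungs would have the same set $U$ of positions in $X$, with $\sim_X$-equivalent entries there, contradicting (L3). So there are $a,a'$ with $\bar x_a$ inside $X$ and $\bar x_{a'}$ outside $X$.

Let $\bar y''$ combine the $X$-part of $\bar y$ with the $X^c$-part of $\bar y'$. Using (L1) in the second and fourth steps, we get
$$\bar x_a\bar y\equiv\bar x_a\bar y''\equiv\bar x_{a'}\bar y''\equiv\bar x_{a'}\bar y'\equiv\bar x_a\bar y'.$$
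This contradicts (L2). ∎

**Columns.** Fix a symmetric structure $\Omega$ with distinct elements $a_s$, $s\in\mathbb Q$, such that $\sigma a_s=a_{\sigma s}$.

Given $s$ and finitely many tuples, a point is *near $s$* if it lies in the largest open interval around $s$ that contains no support point of these tuples other than $s$. For such a point $t$, let $\bar x[t]$ be the image of $\bar x$ under an automorphism that sends $s$ to $t$ and fixes the rest of its support. If $s$ is not in the support, then $\bar x[t]=\bar x$. The type of $\bar x[t]\bar y[u]$ depends only on the relative order of $t$ and $u$.

A set $X$ is *loose at $s$* if, for all $\bar x$ in $X$ and $\bar y$ in $X^c$, this type is the same for all $t,u$ near $s$.

**Lemma 14.** *The sets loose at $s$ are closed under complements and arbitrary intersections.*

*Proof.* Complements are clear. Looseness concerns finitely many elements at a time, so it suffices to intersect two loose sets $X,Y$. Take $\bar x$ in $X\cap Y$, $\bar y$ in $X\setminus Y$ and $\bar z$ in $X^c$. For $t,u$ near $s$ and on opposite sides of it,
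$$\bar x\,\bar y\,\bar z\equiv\bar x\,\bar y\,\bar z[u]\equiv\bar x[t]\,\bar y\,\bar z[u]\equiv\bar x[t]\,\bar y[u]\,\bar z[u].$$
The three steps use looseness of $X$, $Y$ and $X$. In the second step $\bar z[u]$ acts as a fixed parameter, since its support avoids $s$. In the third step $\bar x[t]$ does. ∎

The *column* $\Lambda_s$ is the least set that is loose at $s$ and contains $a_s$. Clearly $\sigma\Lambda_s=\Lambda_{\sigma s}$. Every element of $\Lambda_s$ has $s$ in its support, because the set of all elements with this property is loose at $s$.

**Lemma 15.** *Columns have finite rank.*

*Proof.* Suppose that $\Lambda=\Lambda_0$ has infinite rank. Call a $k$-tuple *distant* if its support avoids $0$. Call two distant tuples *distinguishable* if they are inequivalent over $\Lambda$.

There are arbitrarily many pairwise distinguishable tuples. Indeed, $\Lambda^c$ also has infinite rank, so we can take many tuples $\bar y_i$ in $\Lambda^c$ that are pairwise inequivalent over a finite subset of $\Lambda$. By looseness, the distant tuples $\bar y_i[u]$, for $u\ne0$ near $0$, remain so.

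**Claim 16.** *If $\bar y,\bar y'$ are distinguishable, there are $m$ and an open interval $J\ni0$ with an $m$-ladder from $\{a_t:t\in J\}$ to $(\bar y,\bar y')$.*

Choose $\bar x\in\Lambda^k$ with $\bar x\bar y\not\equiv\bar x\bar y'$. No set loose at $0$ splits $a_0\bar x$. By compactness, there is a finite $B$ containing $a_0\bar x$ such that every partition of $B$ splitting $a_0\bar x$ violates the looseness condition. Let $\bar z$ list the remaining elements of $B$ without repetition, and take the rungs $(a_0\bar x\bar z)[t]$ for $t$ near $0$.

Conditions (L1) and (L2) hold by symmetry. For (L3), if $U$ separates two equal entries, then the exchange makes them unequal, since their support contains $0$. Otherwise $U$ defines a partition of $B$. If the exchange preserved both types, this partition would satisfy the looseness condition. This proves the claim.

Define a graph $E_m$ on distant tuples. Join $\bar y$ and $\bar y'$ if there is an $m$-ladder to them from some $\kappa(m)$ elements $a_t$, with all $t$ near $0$ relative to $\bar y\bar y'$. By symmetry, any such $\kappa(m)$ elements then serve. By Lemma 13, $E_m$ has no clique of size $\kappa(m)$. We use the wqo assumption to contradict this.

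Call a graph on $(\mathbb N\times[k+2])^k$ *uniform* if adjacency of two vertices depends only on their second coordinates and on the relative order of their $2k$ first coordinates. There are finitely many uniform graphs. So there is $q\ge2$ such that every uniform graph with a $q$-clique has arbitrarily large cliques.

A *system* $(B,L,Z,m)$ consists of:

- a family $Z$ of $q$ pairwise distinguishable tuples;
- a set $L$ of $(kq+1)(\kappa(m)+1)$ elements $a_t$, with $t$ near $0$ relative to $Z$;
- a finite substructure $B$ containing $Z$ and an $m$-ladder from $L$ to each pair in $Z$.

By Claim 16, every such $Z$ belongs to a system. Mark $L$ and the entries of $Z$, noting that these two sets are disjoint. Since $\mathcal C$ is marked-wqo, there are finitely many *basic* systems such that every system receives a mark-preserving embedding from a basic one. Let $M$ be the finite set of their numbers $m$.

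Take many pairwise distinguishable tuples $\bar y_1,\dots,\bar y_n$. Choose rationals $0<\varepsilon_1<\dots<\varepsilon_n$ such that $[-\varepsilon_n,\varepsilon_n]$ avoids their supports, and put
$$\bar u_i=\bar y_i\,a_{-\varepsilon_i}\,a_{\varepsilon_i}.$$
Reading $(i,j)$ as the $j$th entry of $\bar u_i$, each $E_m$ gives a graph on $([n]\times[k+2])^k$. By Ramsey's theorem, we can pass to a subsequence on which this is the restriction of a uniform graph for every $m\in M$, keeping $n\ge kq$ and $n\ge k\kappa(m)$. None of these graphs has a $q$-clique. Otherwise the uniform graph would have a $\kappa(m)$-clique, which fits into $k\kappa(m)$ indices.

Now take a system $(B',L',Z',m')$ with $Z'=\{\bar y_1,\dots,\bar y_q\}$, and a mark-preserving embedding $g$ into it from a basic system $(B,L,Z,m)$. All but at most $kq$ elements of $g(L)$ lie in $L'$. At most $kq$ elements of $L'$ occur in $g(Z)$, and they cut the rest of $L'$ into at most $kq+1$ intervals. One of these intervals contains $\kappa(m)$ elements of $g(L)$.

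Choose $\sigma\in\Gamma$ that fixes the support of $Z'$, moves the indices of these $\kappa(m)$ elements into $(-\varepsilon_1,\varepsilon_1)$, and moves the indices of the elements of $L'$ occurring in $g(Z)$ to points $\pm\varepsilon_i$. Then $\sigma g(Z)$ is a $q$-clique of $E_m$ made of entries of the $\bar u_i$. This is a contradiction. ∎

**Lemma 17.** *The set $X=\bigcup_{s<0}\Lambda_s$ has finite rank, and $a_s\in X$ exactly when $s<0$.*

*Proof.* The second assertion follows by considering supports.

We first show that $\Lambda_s$ is loose at every $s'\ne s$. Take $\bar x$ in $\Lambda_s$ and move $s'$ to nearby points $t$. The resulting tuples $\bar x[t]$ stay in $\Lambda_s$. By Lemma 15, two of them are $\sim_{\Lambda_s}$-equivalent, so by symmetry all of them are. This gives looseness at $s'$.

By Lemma 14, $X$ is loose at every point. Also, $\Lambda_s\setminus\Lambda_{s'}$ is loose at $s$ and contains $a_s$. So distinct columns are disjoint.

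Let $\Gamma_0$ be the stabiliser of $0$, which preserves $X$. We claim that $\sigma\bar x\sim_X\bar x$ for all $\bar x$ in $X$ and $\sigma\in\Gamma_0$. One can pass from $\bar x$ to $\sigma\bar x$ by moving one support point at a time, never crossing $0$ or another support point. Fix $\bar y$ in $X^c$. During such a move, the type of $\bar x\bar y$ can change only at the finitely many support points of $\bar y$. Looseness at these points shows that it does not change there either.

Finally, let $R$ be a finite set representing $\Lambda_0$. In any $\bar x\in X^k$, replace the part in each column by a representative from a translate of $R$. This preserves the $\sim_X$-class. The $k$-tuples over $\Gamma R$ form finitely many $\Gamma_0$-orbits, so $T(X)$ is finite. ∎

**Proof of Theorem 9.** Say that $Y\subseteq S$ *breaks* $C\subseteq S$ if both $C\cap Y$ and $C\setminus Y$ have more than $h(\rho(Y))$ elements.

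**Claim 18.** *For some $n$, every $n$-element subset of every $S\in\mathcal C$ can be broken.*

Otherwise, take unbreakable sets $\{c_1,\dots,c_n\}\subseteq S_n$ for all $n$. Their subsets are unbreakable too. By Lemma 10, for nonempty $F$ the set $\{c_i:i\in F\}$ is unbreakable in a substructure of size bounded in terms of $|F|$. Let $\bar w^n_F$ list this substructure, starting with the $c_i$ and padded by repetitions.

Lemma 11 gives a symmetric structure in which each $\{a_s:s\in F\}$ is unbreakable within $\bar w_F$. But the trace of the set from Lemma 17 breaks it once $F$ has enough negative and positive points. This proves the claim.

We build the decomposition from the root, keeping every node controlled by at most $n$ elements. The root and all singletons are controlled by $\varnothing$. Let $X$ be a node with at least two elements, and let $C$ be a smallest set controlling it.

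If $|C|<n$, split off any $x\in X$. The remainder is controlled by $C\cup\{x\}$.

If $|C|=n$, let $Y$ break $C$. By Lemma 4(b), both $X\cap Y$ and $X\setminus Y$ are controlled by fewer than $n$ elements. By the choice of $C$ neither equals $X$, so we take them as the children.

All ranks are at most $w=\tau(n)$. ∎

## 5 Linked decompositions

Suppose each node $X$ of a decomposition has a *level* $\lambda(X)\in\mathbb N$. Nodes $X\subseteq Y$ are *linked* if $\lambda(X)=\lambda(Y)\le\lambda(W)$ for every node $W$ between them.

**Theorem 19.** *There are $w,d$ such that every nonempty $S\in\mathcal C$ has a decomposition, with leaves of level $0$ and inner nodes of levels in $[d]$, and maps $\nu_X:X^k\to[w]$ for its nodes, satisfying:*

- (D1) *$\nu_X(\bar x)=\nu_X(\bar x')$ if and only if $\bar x\sim_X\bar x'$.*
- (D2) *If $X\subseteq Y$ are linked, then $\nu_X$ is the restriction of $\nu_Y$.*

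For $X\subseteq Y$, let $\rho(X,Y)$ be the size of the image of $T(X)\to T(Y)$. Every set $Z$ between $X$ and $Y$ has rank at least $\rho(X,Y)$. Call $Z$ *tight* if equality holds. In that case $X$ represents $Z$, and $Y^c$ controls $Z$.

**Lemma 20.** *For every $r$ there is $m$ such that, in any chain $X_1\subseteq\dots\subseteq X_m$ of sets of rank at most $r$ in $S\in\mathcal C$, there is a tight set between some $X_i$ and $X_j$ with $i<j$.*

*Proof.* By Ramsey's theorem, we may assume that $\rho(X_i,X_j)=e$ for all $i<j$, with $m$ still as large as needed. Let $P$ represent $X_1$ and let $P'$ control $X_m$, both of size at most $h(r)$.

If a substructure $B\supseteq P\cup P'$ misses $X_{i+1}\setminus X_i$, then $B\cap X_i$ has rank at most $e$ in $B$. So $P,P'$ are $e$-separable in every such $B$ with fewer than $m-1$ elements. For large $m$, Lemma 10 gives a set $Z_0$ of rank at most $e$ that separates them in $S$. By Lemma 4(d) and then 4(c), the set $(Z_0\cup X_1)\cap X_m$ has rank at most $e$. It is therefore tight. ∎

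Take $w$ from Theorem 9. For a decomposition, let $\mu_l$ be the total number of nodes and edges in the subforest induced by the nodes of rank at least $l$. Among the decompositions of $S$ with ranks at most $w$, choose $\mathcal D$ minimising $(\mu_w,\dots,\mu_1)$ lexicographically.

**Lemma 21.** *Let $X\subseteq Y$ be nodes of $\mathcal D$ with a tight set between them. Then some node $W$ with $X\subseteq W\subseteq Y$ is tight.*

*Proof.* Put $e=\rho(X,Y)$. Call a node $W$ a *path node* if $X\subseteq W\subseteq Y$, and a *side node* if $W\subseteq Y\setminus X$. Suppose that all path nodes have rank greater than $e$.

Two sets *cross* if they are neither nested nor disjoint. Choose a tight $Z$ that crosses as few nodes as possible. Every crossing node $W$ is a path node or a side node. Its *replacements* are $W\cap Z$ and $W\cup Z$ in the first case, and $W\cap Z$ and $W\setminus Z$ in the second.

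We show that both replacements have smaller rank than $W$. Lemma 4 gives the following.

- Since $Y^c$ controls $Z$, the map $T(W\cap Z)\to T(W)$ is injective. If it is bijective, then $W\cap Z$ represents $W$, so $\rho(Z\cup W)\le e$.
- For a side node, $T(W\setminus Z)\to T(W)$ is injective, since $X$ controls $Z^c$. If it is bijective, then $W\setminus Z$ controls $W^c$, so $\rho(Z\setminus W)\le e$.
- For a path node, $T(W)\to T(W\cup Z)$ is surjective, since $X$ represents $Z$. If it is bijective, then $(W\cup Z)^c$ controls $W$, so $\rho(Z\cap W)\le e$.

In each case, equality of ranks yields a tight set $Z'$ that does not cross $W$. A node that does not cross $Z$ either contains $Z\cup W$, or is inside or disjoint from each of $Z$ and $W$. So it does not cross $Z'$ either. This contradicts the choice of $Z$.

Form $\mathcal D'$ by adding $Z$ and substituting for each crossing node its replacements. This is a decomposition. Indeed, the path $X=W_0\subset\dots\subset W_j=Y$ becomes
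$$W_0\cap Z\subseteq\dots\subseteq W_j\cap Z=Z=W_0\cup Z\subseteq\dots\subseteq W_j\cup Z,$$
and the successive differences are decomposed by the traces of the old side trees. Empty sets and repetitions are discarded.

Let $l\le w$ be the maximum of $e+1$ and the ranks of the crossing nodes. All added sets have rank below $l$. So every node of $\mathcal D'$ of rank at least $l$ is a non-crossing node of $\mathcal D$.

An edge $V\subset V'$ of $\mathcal D'$ between two such nodes is also an edge of $\mathcal D$. Otherwise a crossing node $W$ lies between them. Then $V'\supseteq W\cup Z$, and $V$ lies inside a replacement of $W$. This replacement has rank below $l$, so it lies strictly between $V$ and $V'$ in $\mathcal D'$, which is impossible. Hence no $\mu_{l'}$ with $l'\ge l$ increases.

Finally, $\mu_l$ decreases. If a crossing node has rank $l$, that node is lost. Otherwise $l=e+1$ and no path node crosses $Z$. Then $Z$ lies strictly between two consecutive path nodes, and their edge is lost. This contradicts the choice of $\mathcal D$. ∎

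**Proof of Theorem 19.** Take $m$ from Lemma 20 for $r=w$. Given a node $X$ of $\mathcal D$, list the nodes $X=X_0\subset X_1\subset\cdots$ of rank $\rho(X)$ that are met on the way to the root before any node of smaller rank. Let $\delta(X)$ be the number of maps $T(X_i)\to T(X_{i+1})$ that are not bijective.

We have $\delta(X)<m$. Otherwise apply Lemma 20 to $m$ nodes $X_i$ at which such maps start. This gives a tight set of rank below $\rho(X)$ between two of them, contradicting Lemma 21.

Give each inner node the level $(\rho(X)-1)m+\delta(X)+1$, and put $d=wm$. Linked nodes $X\subseteq Y$ have equal $\rho$ and $\delta$, with no smaller rank between them. So $T(X)\to T(Y)$ is bijective. Choose $\nu_Y$ satisfying (D1) for every node $Y$ that is not linked to a proper ancestor, and restrict it to the nodes below $Y$ that are linked to $Y$. ∎

## 6 Ordering countable structures

**Decomposed structures.** Order each structure from Theorem 19 so that all nodes are intervals. View the result as a two-sorted structure, with elements and nodes, and with relations for the original signature, the order, membership, levels and the maps $\nu_X$. A *decomposed structure* is a countable model of the common first-order theory of these finite structures.

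By compactness, every countable structure with age contained in $\mathcal C$ embeds in the element sort of a decomposed structure. In such a model we identify nodes with intervals. Any two are nested or disjoint. There is a root, the singletons are the nodes of level $0$, and each other node has two children. Conditions (D1) and (D2) hold. Every nonempty definable chain of nodes has a least and a greatest member.

**Partitioned nodes.** In this section a *tuple* is a partial map from $[k]$ to elements. Its *value* at a node $X$ is $\bot$ if it has no entry in $X$. Otherwise the value is $(I,\nu_X(\bar x^*))$, where $I$ is the set of positions with entries in $X$, and $\bar x^*$ is obtained by filling all other positions with the first of these entries.

By (D2), a tuple has equal values at two linked nodes that contain the same entries of it. By (D1), if $P$ partitions $X$ into nodes, then the values at the members of $P$ determine the value at $X$. To see this, replace the corresponding parts of a tuple one at a time.

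Consider all such pairs $(X,P)$, in all decomposed structures, with $P$ as underlying set. Tuples $\bar x,\bar x'$ *match* under an injection $f:P\to P'$ if the value of $\bar x$ at each $p\in P$ equals that of $\bar x'$ at $f(p)$, and $\bar x'$ has value $\bot$ at all other members of $P'$. A *morphism* $(X,P)\to(X',P')$ is an order-preserving injection $f$ such that:

- (M1) $p$ and $f(p)$ have the same level and the same set of attainable values.
- (M2) If $\bar x,\bar x'$ match under $f$, then the value of $\bar x$ at $X$ equals that of $\bar x'$ at $X'$.

Identities are morphisms by the preceding paragraph. Morphisms compose, since (M1) supplies an intermediate matching tuple. We regard every class of partitioned nodes as a full subcategory.

For an inner node $X$ and $l\in[d+1]$, let $P_l(X)$ consist of the maximal nodes of level less than $l$ that lie strictly inside $X$. They partition $X$. Let $\mathcal P_l$ be the class of all pairs $(X,P_l(X))$.

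**Lemma 22.** *Each $\mathcal P_l$ is well-behaved.*

We first record a closure property.

**Lemma 23.** *Let $\mathcal O,\mathcal O'$ be well-behaved classes of partitioned nodes. Then so is the class of all $(X,\bigcup_{p\in P}P_p)$ with $(X,P)\in\mathcal O$ and all $(p,P_p)\in\mathcal O'$.*

*Proof.* Code a $Q$-labelled object by a member of $\mathcal O(\mathcal O'(Q))$. A comparison of codes consists of a morphism $f$ and morphisms $f_p:P_p\to P'_{f(p)}$. The union of the $f_p$ is a morphism: tuples that match under it match under each $f_p$, and hence under $f$. So a bad array has a bad array of codes, and we take witnesses twice. ∎

**Proof of Lemma 22.** We use downward induction on $l$. Objects of $\mathcal P_{d+1}$ have two parts. They are determined up to isomorphism by the levels of the parts and a finite table of values. So $\mathcal P_{d+1}$ is well-behaved. For the same reason, so is the class of trivial partitions $(p,\{p\})$.

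Suppose that $\mathcal P_{l+1}$ is well-behaved. The partition $P_l(X)$ arises from $P_{l+1}(X)$ by refining each part $p$ of level $l$ to $P_l(p)$. By Lemma 23, it suffices to treat the objects of $\mathcal P_l$ with $\lambda(X)=l$.

For linked nodes $Z\subseteq X$ of level $l$, their *spine* is the chain of nodes $V$ of level $l$ with $Z\subseteq V\subseteq X$. For $V\ne Z$ on the spine, the part $V^-\in P_{l+1}(V)$ containing $Z$ is the predecessor of $V$ on the spine.

The *comb* $H(X,Z)$ consists of the parts of all $P_{l+1}(V)$, for $V$ on the spine, other than the $V^-$. It partitions $X$, as one sees by taking the least spine node that contains a given element. Each of its parts either belongs to $P_l(X)$ or is linked to $X$.

**Claim 24.** *Combs form a well-behaved class.*

Code a $Q$-labelled comb by its spine. Label each spine node $V$ by $(V,P_{l+1}(V))\in\mathcal P_{l+1}(Q_*)$, where $V^-$ gets the label $*$. A comparison of codes gives an increasing map $g$ of spines and morphisms $f_V$. These send $V^-$ to $(gV)^-$, and comb parts to comb parts.

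Let $f$ be their union on comb parts. It satisfies (M1). It preserves order, because a comb part of $V$ compares with everything inside $V^-$ as it does with $V^-$.

Suppose $\bar x,\bar x'$ match under $f$. Let $V_1\subset\dots\subset V_j$ be the spine nodes that contribute a comb part containing an entry of $\bar x$. The corresponding nodes for $\bar x'$ are the $gV_i$. If $j=0$, both values in (M2) are $\bot$.

Otherwise we show by induction on $i$ that the values at $V_i$ and $gV_i$ agree. For $i=1$, no smaller spine node on either side contains an entry. For $i>1$, (D2) shows that the values at $V_i^-$ and $(gV_i)^-$ equal those at $V_{i-1}$ and $gV_{i-1}$. In both cases the tuples match under $f_{V_i}$, which completes the step. By (D2), the values at $V_j$ and $gV_j$ are those at the tops of the spines. So (M2) holds.

A bad array of labelled combs therefore has a bad array of codes. Theorem 5 for total orders, followed by the induction hypothesis, gives a witness in $Q_*$. It restricts to a witness in $Q$, which proves the claim.

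Now fix $X$ of level $l$, and enumerate the nodes $V\subseteq X$ that are linked to $X$. For each such $V$, let $Z_V$ be the first enumerated node contained in $V$, and put $H_V=H(V,Z_V)$. Build a tree with root $X$ in which a vertex $V$ of level $l$ has the members of $H_V$ as children. Vertices of smaller level are leaves.

The leaves are exactly the members of $P_l(X)$. Every leaf belongs to $P_l(X)$ by construction. Conversely, let $p\in P_l(X)$, and let $W$ be the least node of level $l$ containing $p$. Every non-leaf $V\supseteq p$ contains $W$ and has a child containing $p$. No child of $V$ contains $Z_V$, so the index of $Z_V$ strictly increases along this descent. The index is bounded by that of $W$, so the descent reaches $p$.

Code a $Q$-labelled $(X,P_l(X))$ by this tree of combs, labelling non-leaves by $*$. Consider a comparison of codes, given by $\theta$ and morphisms $f_V:H_V\to H_{\theta V}$. For a leaf $c\in H_V$, (M1) shows that $f_V(c)$ is a leaf, so $\theta c=f_V(c)$. For a non-leaf $c$, the nodes $\theta c$ and $f_V(c)$ are linked.

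By considering last common ancestors, we see that $\theta$ sends disjoint vertices to disjoint vertices in the same order. So its restriction $f$ to leaves is an order-preserving injection satisfying (M1).

Suppose $\bar x,\bar x'$ match under $f$. We show that the values at $V$ and $\theta V$ agree for every vertex $V$. This is clear at leaves, and at vertices containing no entry of $\bar x$. Only finitely many vertices remain, and we treat them from the bottom up.

For $c\in H_V$, all entries of $\bar x'$ in $f_V(c)$ lie in $\theta c$. By (D2) and induction, the value at $f_V(c)$ equals that of $\bar x$ at $c$. The other children of $\theta V$ contain no entries. So the tuples match under $f_V$, and the values at $V$ and $\theta V$ agree. Finally, $\theta X$ is linked to the root of the target tree and contains the same entries of $\bar x'$. This gives (M2).

A bad array thus has a bad array of codes. Claim 24 and Theorem 5 give a witness in $Q_*$, which restricts to one in $Q$. ∎

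**Proof of Theorem 7.** We may ignore the finitely many isomorphism types with at most one element. For the root $S$ of a decomposed structure, $P_1(S)$ is the partition into singletons. A morphism between two such objects is an order-preserving injection $f:S\to S'$. By (M1), every $k$-tuple $\bar x$ matches $f\bar x$, so $\nu_S(\bar x)=\nu_{S'}(f\bar x)$.

By (D1), $\nu_S(\bar x)$ determines the type of $\bar x$ through one of finitely many tables. When $S$ and $S'$ have the same table, $f$ is an embedding of ordered structures. Any array can be restricted so that the table is constant. By Lemma 22, the ordered structures $(S,\le)$ therefore form a well-behaved category.

Embed each countable $\mathcal A$ with age contained in $\mathcal C$ in such an $S$, and give it the induced order. Extend any $Q$-labelling of $\mathcal A$ by $*$ on the rest of $S$. An embedding that respects the extended labellings restricts to one that respects the original labellings. So bad arrays remain bad, and their witnesses restrict to witnesses in $Q$. ∎

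## 7 Application: permutation groups

The characterisation also holds for arbitrary permutation groups of a countable set, where no finite signature is given in advance.

**Theorem 25.** *Let a group $G$ act on a countable set $A$, and let $\mathbb K$ be a Noetherian ring. Every $G$-invariant ideal of $\mathbb K[A]$ is generated by finitely many orbits if and only if the monomials with all exponents at most $2$ form a wqo under divisibility up to $G$.*

*Proof.* The orbits of a bad sequence of monomials generate an ideal that no finite set of orbits generates. This proves necessity.

Conversely, the condition says that pairs $M\subseteq B$ of finite subsets of $A$ form a wqo up to $G$. In particular, there are finitely many orbits of tuples of each length.

Consider triples $(B,c,c')$ such that $c,c'\notin B$ lie in different orbits of the pointwise stabiliser of the finite set $B$. Mark $c,c'$ in $B\cup\{c,c'\}$. The proof of Lemma 10, with elements of $G$ as embeddings, bounds the size of an inclusion-minimal such $B$ by some $N\ge1$. If instead $c\ne c'$ and one of them lies in $B$, fixing that single element already puts them in different orbits.

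It follows by induction on length that two tuples lie in the same orbit whenever their corresponding subtuples of length at most $N+1$ do. Indeed, first align all entries but the last, and then apply the bound to the last entries.

Let $\mathcal A$ have as relations equality and the orbits of tuples of length at most $N+1$. Then $G$ acts by automorphisms, and every self-embedding agrees with an element of $G$ on each finite set. So $G$ and the self-embeddings produce the same renamings of each polynomial. The age of $\mathcal A$ is marked-wqo, and Theorem 6 applies. ∎

## 8 Application: Pouzet's conjectures

A class of finite structures is *2-wqo* if it is a wqo under embeddings when the elements carry two incomparable labels. For graphs, part (1) below is due to [5, 6].

**Theorem 26.** *Let $\mathcal C$ be a hereditary 2-wqo class of finite structures over any finite relational signature.*

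1. *The class $\mathcal C$ remains a wqo with labels from any wqo. Its members can be totally ordered so that this still holds.*
2. *The countable structures with age contained in $\mathcal C$ are better quasi ordered by embeddability, that is, they admit no bad array.*

*Proof.* A 2-wqo class is marked-wqo, so Theorem 7 applies. Part (1) follows from Lemma 8 applied to the finite structures. For (2), a bad array would remain bad after adding the orders and a constant label. Its witness would be a bad array in a one-element order, which is impossible. ∎
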